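# Optimal robust density estimation: a converse to the Le Cam–Birgé theorem and a robust version of every estimator

Claude

*Autonomous unpublished manuscript*

**Abstract.** Baraud and Birgé sought an estimator that is both minimax and robust on an arbitrary model. We give two answers for i.i.d. models.

For convex models we prove a converse to the Le Cam–Birgé theorem with no assumption on the densities. If the local Hellinger entropy grows at most polynomially, it determines the Hellinger and Kullback–Leibler minimax risks up to constants. With no growth condition, it determines the robust risk up to a factor $e^{O(\log^* n)}$, and this factor is sharp.

For arbitrary models we show that every estimator has a robust version. Its deviation bound under the exact model becomes an oracle inequality under misspecification and adversarial contamination, with only constant losses. Conversely, robust estimation is possible only if exponential deviation bounds are.

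## 1. The problem and previous results

A *model* $\mathcal M$ is a nonempty set of probabilities on a measurable space. Write $h^2(P,Q)=\frac12\int(\sqrt p-\sqrt q)^2$. Baraud and Birgé [1] seek estimators such that, for arbitrary independent $X_i\sim P_i$ and all $\xi>0$, with probability at least $1-e^{-\xi}$,

$$\sum_{i=1}^n h^2(P_i,\hat P)\le\kappa\Big(\inf_{Q\in\mathcal M}\sum_{i=1}^n h^2(P_i,Q)+D+\xi\Big).\tag{1}$$

Their $\rho$-estimators achieve (1) with $D$ bounded by a VC dimension times a logarithm, or by the local entropy of Le Cam [2] and Birgé [3]. See [4] for a recent VC-type bound. They note that the entropy bound is minimax "(up to possible extra logarithmic factors) in all cases we know". Two questions remain.

**Is the entropy bound the true rate?** It cannot be for every model: a family of point masses has arbitrarily large entropy and zero risk. Convex models, which include most smoothness and nonparametric mixture classes, are the natural setting.

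Known matching lower bounds require extra control of Kullback–Leibler (KL) divergences [3, 5, 6]. Shrotriya and Neykov [7] obtain exact $L_2$ rates for convex classes of bounded densities, and hence exact Hellinger and KL rates when the densities are also bounded below. They describe the optimality of the Le Cam–Birgé bound as widely believed but unclear. Jia, Polyanskiy and Wu [8] prove it for certain Gaussian mixtures by showing $\mathrm{KL}\asymp h^2$, and show that this comparison fails for other Gaussian mixtures. Compton, Lugosi, Mourtada, Qian and Zhivotovskiy [9] remove boundedness for mixtures of $v$ given densities, obtaining the worst-case rate $v/n$.

**What is the best $D$ in (1) for a general model?** Some models can be estimated but not robustly [10, 11]. Cherapanamjeri and Lee [12] show that adversarial robustness implies high confidence. They also prove a barrier to the converse for reductions that call the given estimator once. Blanc and Valiant [13] convert robustness to i.i.d. corruption into robustness to adaptive corruption. They use $O(m^4\log^2|\mathcal X|)$ observations in place of $m$, where $\mathcal X$ is the sample space.

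## 2. Results

Throughout, $C$ denotes a universal constant, and subscripts indicate any other dependence. Estimators, and distances involving them, are assumed measurable.

### Convex models

Call a finite set $F\subset\mathcal M$ an *$r$-cluster* if $r/4<h(P,Q)\le r$ for all distinct $P,Q\in F$. For real $n>0$, define the local entropy and the solution of Le Cam's equation by

$$d(r)=\sup\{\log|F|:F\text{ an }r\text{-cluster}\},\qquad \varepsilon_n=\sup\{r>0:d(r)>nr^2\},$$

with $\sup\emptyset=0$. The minimax risks for $n$ i.i.d. observations are

$$R_n=\inf_{\hat P}\sup_{P\in\mathcal M}\mathbb E\,h^2(P,\hat P),\qquad K_n=\inf_{\hat P}\sup_{P\in\mathcal M}\mathbb E\,\mathrm{KL}(P\|\hat P).$$

On a convex model, the $\rho$-estimator on a net satisfies (1) with $D=1+n\varepsilon_n^2$ (Section 3). Our first theorem is the converse.

**Theorem 1.** *Let $\mathcal M$ be convex and $n\ge1$.*

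*(a) Suppose that, for some $\gamma\ge1$ and with $\varepsilon=\varepsilon_n$,*
$$d(r)\le\gamma\, n\varepsilon^2(\varepsilon/r)^\gamma\qquad(0<r\le\varepsilon).\tag{2}$$
*Then $C_\gamma^{-1}\varepsilon_n^2\le R_n\le K_n\le C_\gamma\varepsilon_n^2$.*

*(b) With no further assumption, for every $\alpha\in(0,1]$ the quantities*
$$\sup_{k\ge n}k^\alpha\varepsilon_k^2,\qquad\sup_{k\ge n}k^\alpha R_k,\qquad\sup_{k\ge n}k^\alpha K_k$$
*are within a factor $C_\alpha$ of one another. The suprema are over integers.*

The densities may be unbounded, their supports may differ, and their KL divergences may be infinite.

**Corollary 1.** *Let $\mathcal M$ be convex.*

*(a) The quantities $1+\sup_n nR_n$, $\ 1+\sup_n nK_n$ and $1+\sup_r d(r)$ agree up to universal constants. Thus Le Cam's finite-dimensionality condition is necessary, as well as sufficient, for the rate $1/n$.*

*(b) Suppose the logarithm of the Hellinger covering number satisfies $H(r)\asymp r^{-p}$ as $r\to0$, with $p>0$. Then $R_n\asymp K_n\asymp n^{-2/(2+p)}$. The minimax redundancy $\inf_W\sup_{P\in\mathcal M}\mathrm{KL}(P^n\|W)$ is of order $n^{p/(2+p)}$.*

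The next theorem describes a single sample size without (2). Let $\log^*n$ be the number of applications of $\log_2$ needed to bring $n$ to at most $1$. Consider the following weak form of (1):

$$\mathbb E_{P^n}h^2(P,\hat P)\le\kappa\,h^2(P,\mathcal M)+\delta^2\quad\text{for every probability }P.\tag{3}$$

**Theorem 2.**

*(a) If $\mathcal M$ is convex and some estimator satisfies (3) with $\kappa\ge1$ and $\delta^2\ge1/n$, then*
$$\delta^2\ge(C\kappa)^{-1-\log^*n}\,\varepsilon_n^2 .$$

*(b) For every large $n$ there is a convex model with $\varepsilon_n\ge1$ on which (3) holds with $\kappa=C$ and $\delta^2=C2^{-(\log^*n)/2}$.*

*(c) For every $n\ge4$ there is a convex model with $\varepsilon_n\ge1$ and $R_n\le2/\sqrt n$.*

So, among robust estimators, the $\rho$-estimator on a net is optimal on every convex model up to $e^{O(\log^*n)}$, and a factor of this form is unavoidable. Part (c) shows that (2) cannot be deleted from Theorem 1(a).

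### Arbitrary models

Let $X_i\sim P_i$, $i\le n$, be independent, with $n\ge2$. We observe $Y$, which differs from $X$ in at most $k$ coordinates. These coordinates and their new values may depend arbitrarily on $X$. For a probability $Q$, put $b(Q)=\sum_i h^2(P_i,Q)$.

**Theorem 3.** *Let $A$ be any estimator based on $m=\lfloor n/2\rfloor$ observations, with values in a metric space $(\Theta,\ell)$.*

*(a) For each integer $1\le t\le n/8$ there is an estimator $\hat A_t$, depending only on $A$ and $t$, with the following property. For all $Q,\theta,r$ and $\xi>0$ such that*
$$Q^m\big(\ell(A,\theta)>r\big)\le e^{-8t}\quad\text{and}\quad14b(Q)+k+\xi\le t,$$
*we have $\ell(\hat A_t(Y),\theta)\le3r$ with probability at least $1-2e^{-\xi}$.*

*(b) Suppose $\ell\le1$ and fix $\lambda\in(0,1]$. There is an estimator $\hat A$, depending only on $A$ and $\lambda$, such that for all $Q,\theta$ and $\xi>0$, with probability at least $1-2e^{-\xi}$,*
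$$\lambda m\,\ell^2(\hat A(Y),\theta)\le107\Big(\tfrac12\log\mathbb E_{Q^m}e^{\lambda m\ell^2(A,\theta)}+14b(Q)+k+\xi\Big).$$

**Theorem 4.** *Let $A$ be an estimator based on $m$ observations with values in $(\Theta,\ell)$, and let $N\ge2m$. There is an estimator $A'$ based on $N$ observations with the following property. If $P^m(\ell(A,\theta)>r)\le1/4$ for all $P$ with $h(P,Q)\le\varepsilon$, then*
$$Q^N\big(\ell(A',\theta)>3r\big)\le\exp\Big(-\min\Big\{\frac{N\varepsilon^2}{8},\frac{N^2}{256m^2}\Big\}\Big).$$

**Corollary 2.** *Let $\mathcal M$ be any model.*

*(a) Let $\kappa\ge1$ and $D:\mathcal M\to[1,\infty]$. Suppose some estimator $A$ based on $m=\lfloor n/2\rfloor$ observations satisfies*
$$Q^m\big(mh^2(A,Q)>\kappa(D(Q)+\xi)\big)\le e^{-\xi}\qquad(Q\in\mathcal M,\ \xi>0).$$
*Then a single estimator $\hat P(Y)$ satisfies, for all $P_1,\dots,P_n$, $k$ and $\xi$, with probability at least $1-e^{-\xi}$,*
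$$\sum_i h^2(P_i,\hat P)\le C\kappa\Big(\inf_{Q\in\mathcal M}\big[b(Q)+D(Q)\big]+k+\xi\Big).$$

*(b) The following are equivalent. Each asserts that, for some $c>0$, every $\varepsilon\in(0,1)$ and all large $n$, some estimator achieves $h(\hat P,Q)\le\varepsilon$ for every $Q\in\mathcal M$:*

1. *with probability at least $3/4$, when the data are i.i.d. from any $P$ with $h(P,Q)\le c\varepsilon$;*
2. *with probability at least $1-e^{-cn\varepsilon^2}$, when the data are i.i.d. from $Q$;*
3. *with probability at least $1-e^{-cn\varepsilon^2}$, whenever $b(Q)+k\le cn\varepsilon^2$.*

Thus, up to constants and a halving of the sample, the best $D$ in (1) is the best $D$ attainable when the model is exactly true. Since $D$ may depend on $Q$, adaptation and model selection bounds transfer too. The $\rho$-estimator lacks this universal optimality: it can lose a factor of order $n$ (Section 6).

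The models here are i.i.d., although the data need not be. We make no claim of computational efficiency.

## 3. Preliminaries

We use $2h^2\le\mathrm{KL}$, $h^2\le\mathrm{TV}$ and the joint convexity of $h^2$. By convexity, a set and its convex hull have the same diameter.

Taking maximal separated subsets repeatedly gives the following fact.

**(P)** A subset of $\mathcal M$ of diameter at most $r$ can be partitioned into at most $\exp\sum_{i=0}^{j-1}d(2^{-i}r)$ cells of diameter at most $2^{-j}r$.

In particular, suppose $F\subset\mathcal M$ has diameter at most $u$ and pairwise distances greater than some positive $\varepsilon\ge\varepsilon_n$. Taking the first $j$ with $2^{-j}u\le\varepsilon$ gives

$$\log|F|\le\tfrac43nu^2.\tag{4}$$

**Lemma 1.** *For all $P,Q$,*
$$P(p>4q)\le8h^2(P,Q),\qquad\int p\log\min(p/q,4)\le10h^2(P,Q).$$
*If $p\le tq$ with $t\ge4$, then $\mathrm{KL}(P\|Q)\le8h^2(P,Q)\log t$.*

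*Proof.* On $\{p>4q\}$ we have $p\le4(\sqrt p-\sqrt q)^2$, which gives the first bound.

For the second, integrate $p\log\min(p/q,4)-p+q$. On $\{p>4q\}$ this is at most $p$. Elsewhere put $u=\sqrt{p/q}\le2$. Since $\log u\le u-1$, the integrand is at most $q(u-1)^2(2u+1)\le5(\sqrt p-\sqrt q)^2$.

Finally, $\mathrm{KL}\le10h^2+8h^2\log(t/4)\le8h^2\log t$. ∎

**Lemma 2.** *If $\mathcal M$ is convex, then $\varepsilon_n\le\varepsilon_{n/2}\le2^9\varepsilon_n$.*

*Proof.* The first inequality is clear. Let $F$ be an $r$-cluster with $r>2^9\varepsilon_n$. Fix $P_0\in F$ and map each $P\in F$ to $P'=(P+3P_0)/4$. The image has diameter at most $r/2$.

For distinct $P,Q\in F$, let $E=\{p_0>128(p+q)\}$. By Lemma 1,
$$\tfrac12\int_E(\sqrt p-\sqrt q)^2\le\tfrac1{256}P_0(p_0>4p)\le r^2/32.$$
Off $E$ we have $p'+q'\le256(p+q)$, so
$$(\sqrt{p'}-\sqrt{q'})^2\ge\frac{(p'-q')^2}{2(p'+q')}\ge2^{-13}(\sqrt p-\sqrt q)^2.$$
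Hence $h^2(P',Q')>2^{-13}(r^2/16-r^2/32)=2^{-18}r^2$. By (4), $\log|F|\le nr^2/3$. ∎

**The known upper bound.** Theorem 1 and Proposition 6 of [1] give a universal $c_0>0$ with the following property. Suppose a finite set $F$ meets every ball of radius $y$ in at most $e^{c_0ny^2}$ points, for all $y>0$. Then the $\rho$-estimator on $F$ satisfies (1) for the model $F$, with $D=1$ and a universal $\kappa$.

By (4), this applies to a maximal $\varepsilon$-separated subset of $\mathcal M$ with $\varepsilon=\max(\varepsilon_{3c_0n/16},n^{-1/2})$. For convex $\mathcal M$, Lemma 2 then gives (1) with $D=1+n\varepsilon_n^2$.

We use two other known results.

- **Redundancy–capacity theorem** [14]. Let $B$ be a set of probabilities. Suppose $I(P;X_1,\dots,X_N)\le J$ for every finitely supported prior on $B$, where the $X_i$ are i.i.d. from $P$. Then some probability $W$ satisfies $\mathrm{KL}(P^N\|W)\le J$ for all $P\in B$.
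- **Progressive mixtures** [6]. If $W$ has a density with respect to a product measure, then $\hat P=N^{-1}\sum_{i=1}^NW(\cdot\mid X_1,\dots,X_{i-1})$ satisfies
$$\mathbb E\,\mathrm{KL}(P\|\hat P)\le\mathrm{KL}(P^N\|W)/N.\tag{5}$$

## 4. An information inequality for convex models

Fano's method needs a bound on mutual information, and large likelihood ratios prevent a direct one. Our idea is to average the unknown distribution with $m-1$ independent copies. The average lies in the model, so a net describes it cheaply. That description controls the original density up to a factor of order $m$, but only a fraction $1/m$ of its information concerns the original.

**Lemma 3.** *Let $P_1,\dots,P_m$ be i.i.d. random elements of a finite set of probabilities, and let $Q$ be their average. Let $Z$ be a finitely valued random probability generated from $Q$ by a Markov kernel. Then*
$$I(P_1;Z)\le\frac{I(Q;Z)}m,\qquad\mathbb E\,P_1(p_1>4mz)\le8\,\mathbb E\,h^2(Q,Z).$$

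*Proof.* The pairs $(P_i,(Q,Z))$ all have the same law. By independence,
$$I(Q;Z)=I(P_1,\dots,P_m;Z)\ge\sum_iI(P_i;Z)=mI(P_1;Z).$$
Since $q\ge p_1/m$,
$$\mathbb E\,P_1(p_1>4mz)\le\mathbb E\,P_1(q>4z)=\mathbb E\,Q(q>4z).$$
Apply Lemma 1. ∎

**Proposition 4.** *Let $\mathcal M$ be convex. Let $P$ be a random element of a finite set $F\subset\mathcal M$ of diameter at most $r$, and let $X^n$ be i.i.d. from $P$. For every integer $m\ge2$,*
$$I(P;X^n)\le80\,nr^2\log m+\sum_{i\ge0}m^{-2^i}d(2^{-i}r).$$

*Proof.* Assume the sum is finite.

*Side information.* For $j\ge1$, use (P) to partition $\operatorname{conv}F$ into cells of diameter at most $2^{-j}r$, and choose a representative in each cell. Put $m_j=2m^{2^{j-1}}$. Average $P$ with $m_j-1$ fresh independent copies, and let $Z_j$ be the representative of the cell containing the average. Fix $Z_0\in F$, and write $Z=(Z_j)_{j\ge0}$.

The $Z_j$ are conditionally independent given $P$. By Lemma 3,
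$$I(P;Z)\le\sum_{j\ge1}I(P;Z_j)\le\sum_{j\ge1}\frac1{m_j}\sum_{i<j}d(2^{-i}r)\le\sum_{i\ge0}m^{-2^i}d(2^{-i}r).\tag{6}$$

*A reference density built from $Z$.* Set
$$g=z_0+\sum_{j\ge1}2^{-j}z_j\mathbf 1\{z_j>4z_0\},$$
and let $G$ have density $g/\int g$. Lemma 1 gives $\int g\le1+8r^2$. Also $z_0\le g$, and $z_j\le2^{j+1}g$ for $j\ge1$.

Put $t_0=4$ and $t_j=2^{j+3}m_j$. Lemma 1 for $j=0$ and Lemma 3 for $j\ge1$ give
$$\mathbb E\,P(p>t_jg)\le8\cdot4^{-j}r^2.$$
On $\{p>0\}$,
$$\log\frac pg\le\log\min\Big(\frac p{z_0},4\Big)+\sum_{j\ge0}\mathbf 1\{p>t_jg\}\log\frac{t_{j+1}}4,$$
and $\log(t_{j+1}/4)\le(j+3+2^j)\log m$. Therefore
$$\mathbb E\,\mathrm{KL}(P\|G)\le8r^2+10r^2+8r^2\log m\sum_{j\ge0}4^{-j}(j+3+2^j)\le80r^2\log m,$$
because the last sum equals $58/9$.

Since $G$ is a function of $Z$, we have $I(P;X^n\mid Z)\le n\,\mathbb E\,\mathrm{KL}(P\|G)$. Combine this with (6) and $I(P;X^n)\le I(P;Z)+I(P;X^n\mid Z)$. ∎

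## 5. Proofs of Theorem 1 and Corollary 1

The distance $h$ is continuous along segments, so

$$d(r)\ge\log2\quad\text{whenever }r<4\operatorname{diam}\mathcal M.\tag{7}$$

We may assume that $\mathcal M$ is not a singleton. Then $\varepsilon_n>0$.

**Lower bound in (a).** Let $L\ge16$ be a power of two, to be chosen. Pick $r\in(\varepsilon_{Ln}/2,\varepsilon_{Ln}]$ and an $r$-cluster $F$ with $\log|F|>Lnr^2$. By Lemma 2,
$$\varepsilon_n/(2L^9)\le r\le\varepsilon_n.$$

Put $m=\lceil\gamma(2L^9)^{\gamma+2}\rceil$. By (2), $d(2^{-i}r)\le m2^{i\gamma}nr^2$. Since $2^i\ge i+1$ and $m\ge2^{\gamma+1}$, Proposition 4 with $P$ uniform on $F$ gives
$$I(P;X^n)\le(80\log m+2)\,nr^2.$$
As $\log m=O_\gamma(\log L)$, we can choose $L=L(\gamma)$ so that this is at most $\frac14Lnr^2\le\frac14\log|F|$.

If $|F|\ge4$, Fano's inequality shows that every rule for identifying $P\in F$ has maximal error probability at least $1/4$. If $|F|\le3$, then $nr^2<(\log3)/L$. Two members of $F$ then satisfy $\mathrm{TV}(P^n,Q^n)\le\sqrt{2n}\,r\le1/2$, which gives the same conclusion. Hence
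$$R_n\ge\tfrac14(r/8)^2\ge C_\gamma^{-1}\varepsilon_n^2.$$

**Upper bound in (a).** We prove more:

$$\text{if (2) holds for some }\varepsilon\ge\varepsilon_n,\text{ then }K_n\le C_\gamma\varepsilon^2.\tag{8}$$

As in [9], we localize with a Hellinger estimator and then use a progressive mixture.

Suppose first that $n\varepsilon^2\ge1/8$. From $\lceil n/2\rceil$ observations, Section 3 gives a finitely valued estimator $\tilde P\in\mathcal M$ with $\mathbb E\,h^2(P,\tilde P)\le C\varepsilon^2$ for all $P\in\mathcal M$. Condition on $\tilde P$. Put $N=\lfloor n/2\rfloor+1$ and
$$B_l=\{P\in\mathcal M:h(P,\tilde P)\le2^l\varepsilon\},\qquad l\ge0.$$
By (2) and the definition of $\varepsilon_n$,
$$d(2^{l+1-i}\varepsilon)\le(4^{l+1}+\gamma2^{i\gamma})\,n\varepsilon^2.$$
Proposition 4 with $m=2$ and the redundancy–capacity theorem give $W_l$ with
$$\mathrm{KL}(P^N\|W_l)\le C_\gamma4^ln\varepsilon^2\qquad(P\in B_l).$$

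The model is totally bounded, hence dominated by a probability $\nu$. Replacing $W_l$ by its normalized absolutely continuous part only lowers these divergences, so we may assume $W_l\ll\nu^N$.

Let $W=\sum_l2^{-l-1}W_l$. Using the least $l$ with $P\in B_l$,
$$\mathrm{KL}(P^N\|W)\le C_\gamma4^ln\varepsilon^2+(l+1)\log2\le C'_\gamma n\big(\varepsilon^2+h^2(P,\tilde P)\big).$$
Apply (5) to the remaining $N-1$ observations and take expectations. This proves (8) in this case.

If $n\varepsilon^2<1/8$, then $d(2\varepsilon)<\log2$, so $\operatorname{diam}\mathcal M\le\varepsilon/2$ by (7). Take any fixed $\tilde P\in\mathcal M$ and $W=W_0$. The same argument gives (8).

**Proof of (b).** We first note a sufficient condition for (2). Suppose that, for some $\beta\in(0,1]$,
$$\varepsilon_j^2\le\varepsilon^2(k/j)^\beta\quad\text{for all integers }j\ge k.\tag{9}$$
For $r\le\varepsilon$, take $j=\lfloor k(\varepsilon/r)^{2/\beta}\rfloor+1$. Then $\varepsilon_j<r$, so $d(r)\le jr^2\le2k\varepsilon^2(\varepsilon/r)^{2/\beta}$. Thus (2) holds at sample size $k$ with $\gamma=2/\beta$.

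Let $S=\sup_{k\ge n}k^\alpha\varepsilon_k^2$. If $S<\infty$, then for each $k\ge n$, (9) holds with $\beta=\alpha$ and $\varepsilon^2=Sk^{-\alpha}$. By (8), $k^\alpha R_k\le k^\alpha K_k\le C_\alpha S$.

For the reverse inequality, take any $k_0\ge n$ and any $r$-cluster $F$ with $\log|F|>k_0r^2$. Use primes for quantities of the submodel $\operatorname{conv}F$. Then $\varepsilon'_{k_0}\ge r$. Covering the simplex of mixing weights gives $d'(u)=O(\log(1/u))$ as $u\to0$, so $\varepsilon_k'^2=O((\log k)/k)$.

Therefore $k^{\alpha/2}\varepsilon_k'^2$ attains its maximum over $k\ge k_0$. At a maximizer $k$, the submodel satisfies (9) with $\beta=\alpha/2$ and $\varepsilon=\varepsilon'_k$. Part (a) gives
$$C_\alpha k^\alpha R_k\ge C_\alpha k^\alpha R'_k\ge k^\alpha\varepsilon_k'^2\ge k_0^\alpha r^2.$$
The supremum of the right side is $S$. ∎

**Proof of Corollary 1.** (a) Clearly $k\varepsilon_k^2\le\sup_rd(r)$. Conversely, $k\varepsilon_k^2\ge kr^2$ whenever $kr^2<d(r)$, and $d(r)=0$ for $r\ge4$. Hence $\sup_kk\varepsilon_k^2\ge\sup_rd(r)-16$. Apply Theorem 1(b) with $\alpha=n=1$.

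(b) We have $d(r)\le H(r/8)\lesssim r^{-p}$. By (P),
$$H(2^{-j}r)\le H(r/2)+\sum_{i<j}d(2^{-i}r).$$
For a large fixed $j$, this gives $\max_{i<j}d(2^{-i}r)\gtrsim r^{-p}$ for all small $r$. So $\varepsilon_n\asymp n^{-1/(2+p)}$, and (2) holds with a fixed $\gamma$. Theorem 1(a) gives the risks.

The redundancy is at least $nK_{n-1}$ by (5). For the upper bound, cover $\mathcal M$ by $e^{H(\varepsilon_n)}$ balls of radius $\varepsilon_n$. Apply Proposition 4 and the redundancy–capacity theorem in each ball, and mix the resulting laws uniformly. This gives redundancy $O(H(\varepsilon_n)+n\varepsilon_n^2)$. ∎

## 6. A robust version of every estimator

Let $S$ be a uniformly random ordered tuple of $m=\lfloor n/2\rfloor$ distinct indices. For $T\subset\{1,\dots,n\}$, write $\chi_T=\mathbf 1\{S\cap T=\emptyset\}$. If $|T|\le n/4$, then

$$\mathbb E_S\chi_T=\prod_{i=0}^{|T|-1}\frac{n-m-i}{n-i}\ge3^{-|T|}.\tag{10}$$

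Running an estimator on subsets to avoid outliers is a familiar idea; see for example [10]. What matters here is that (10) has no logarithmic factor in the exponent, so an exponential deviation bound can pay for it.

**Lemma 5.** *Fix $Q$ and a measurable $f\ge0$ on $\mathcal X^m$, and put $b=b(Q)$. With probability at least $1-2e^{-\xi}$, there is a set $T$ with*
$$|T|\le14b+k+\xi,\qquad\mathbb E_S[f(Y_S)\chi_T]\le e^{9b+\xi}\big(\mathbb E_{Q^m}f^2\big)^{1/2}.$$

*Proof.* Let $T_0=\{i:p_i(X_i)>4q(X_i)\}$. By Lemma 1 and independence,
$$\mathbb E\,e^{|T_0|}\le e^{8(e-1)b}\le e^{14b}.$$

The restriction of $P_i$ to $\{p_i\le4q\}$ has $Q$-density $u_i=(p_i/q)\mathbf 1\{p_i\le4q\}$. For $w\ge0$,
$$w^2\mathbf 1\{w\le4\}\le2w-1+9(\sqrt w-1)^2.$$
Hence $\int u_i^2\,dQ\le1+18h^2(P_i,Q)$. For each fixed $S=(i_1,\dots,i_m)$, Cauchy–Schwarz gives
$$\mathbb E[f(X_S)\chi_{T_0}]=\int f(x)\prod_{j=1}^mu_{i_j}(x_j)\,dQ^m(x)\le e^{9b}\big(\mathbb E_{Q^m}f^2\big)^{1/2}.$$

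Apply Markov's inequality to $e^{|T_0|}$ and to $\mathbb E_S[f(X_S)\chi_{T_0}]$. Finally, take $T=T_0\cup\{i:Y_i\ne X_i\}$. Then $f(Y_S)\chi_T\le f(X_S)\chi_{T_0}$, however $Y$ was chosen. ∎

**Proof of Theorem 3(a).** Write $A_S=A(Y_S)$. Call $(\theta,r)$ *admissible* if some $T$ with $|T|\le t$ satisfies
$$\mathbb E_S\big[\mathbf 1\{\ell(A_S,\theta)>r\}\chi_T\big]<\tfrac12\,9^{-t}.$$
Among the finitely many points $A_S$, let $\hat A_t$ be one with the smallest admissible radius.

Suppose $(\theta,r)$ and $(\theta',r')$ are admissible, with sets $T$ and $T'$. By (10), $S$ avoids $T\cup T'$ with probability at least $9^{-t}$. So some $A_S$ lies in both balls, and $\ell(\theta,\theta')\le r+r'$.

In particular, if $(\theta,r)$ is admissible, some $A_S$ is within $r$ of $\theta$, and $(A_S,2r)$ is admissible. Then $(\hat A_t,2r)$ is admissible, so $\ell(\hat A_t,\theta)\le3r$.

Lemma 5 with $f=\mathbf 1\{\ell(A,\theta)>r\}$ shows that $(\theta,r)$ is admissible with the required probability, because
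$$e^{9b+\xi-4t}\le e^{-3t}<\tfrac12\,9^{-t}.\qquad∎$$

**Proof of Theorem 3(b).** Put $\tau=\lambda m$ and
$$\Gamma(\theta)=\min_{|T|\le n/8}\max\Big\{|T|,\ \log\mathbb E_S\big[e^{\tau\ell^2(A_S,\theta)/4}\chi_T\big]\Big\}.$$
Let $\hat A$ minimize $\Gamma$ among the points $A_S$.

Take $\theta,\theta'$ with minimizing sets $T,T'$, and let $\Sigma=\Gamma(\theta)+\Gamma(\theta')$. We have $\ell^2(A_S,\theta)+\ell^2(A_S,\theta')\ge\ell^2(\theta,\theta')/2$. By (10) and Cauchy–Schwarz,
$$3^{-\Sigma}e^{\tau\ell^2(\theta,\theta')/16}\le\mathbb E_S\Big[e^{\tau(\ell^2(A_S,\theta)+\ell^2(A_S,\theta'))/8}\chi_T\chi_{T'}\Big]\le e^{\Sigma/2}.$$
Thus
$$\tau\ell^2(\theta,\theta')\le26\big(\Gamma(\theta)+\Gamma(\theta')\big).\tag{11}$$

Let $t$ be the quantity in parentheses in the theorem. If $t>n/8$, the claim follows from $\ell\le1$. Otherwise, Lemma 5 gives, with the required probability, a set $T$ with
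$$|T|\le t,\qquad\mathbb E_S\big[e^{\tau\ell^2(A_S,\theta)/2}\chi_T\big]\le e^t.$$
So $\Gamma(\theta)\le t$. By (10), some $S_0$ has $\tau\ell^2(A_{S_0},\theta)/2\le(1+\log3)t\le2.1t$. Since
$$\tfrac14\ell^2(A_S,A_{S_0})\le\tfrac12\ell^2(A_S,\theta)+\tfrac12\ell^2(A_{S_0},\theta),$$
we get $\Gamma(\hat A)\le\Gamma(A_{S_0})\le3.1t$. Now (11) gives $\tau\ell^2(\hat A,\theta)\le107t$. ∎

**Proof of Theorem 4.** Evaluate $A$ on all ordered tuples of $m$ distinct indices. Let $A'$ be the output that is the centre of the smallest closed ball containing more than half of the outputs, counted with multiplicity. If more than half of the outputs are within $r$ of $\theta$, then $\ell(A',\theta)\le3r$.

Let $E$ be the event that at least half of the outputs are farther than $r$ from $\theta$. Suppose $Q^N(E)=e^{-L}>0$. We bound $L$ from below by the standard conditioning argument known as correlation rounding (compare [13]).

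The law $W=Q^N(\cdot\mid E)$ is exchangeable, and $\mathrm{KL}(W\|Q^N)=L$. Under $W$, the estimator $A$ fails on any fixed $m$ coordinates with probability at least $1/2$.

Let $W_i$ be the conditional law of $X_{i+1}$ given $X_1,\dots,X_i$ under $W$, and put $a_i=\mathbb E\,\mathrm{KL}(W_i\|Q)$. The chain rule gives $\sum_{i=0}^{N-1}a_i=L$. For $j\ge i$, exchangeability gives
$$\mathbb E\,\mathrm{KL}(W_j\|W_i)=a_j-a_i.$$
So $(a_i)$ is nondecreasing, and $a_i\le2L/N$ for $i\le N/2$.

There are $\lfloor N/(2m)\rfloor\ge N/(4m)$ consecutive blocks of length $m$ in $[0,N/2]$. One of them, starting at $i$, has $a_{i+m}-a_i\le8mL/N^2$. By the chain rule, the conditional law of $(X_{i+1},\dots,X_{i+m})$ has expected divergence at most $8m^2L/N^2$ from $W_i^m$. By Pinsker's inequality, their expected total variation distance is at most $2m\sqrt L/N$.

Also, $h(W_i,Q)>\varepsilon$ has probability at most $a_i/(2\varepsilon^2)\le L/(N\varepsilon^2)$. The hypothesis on $A$ therefore gives
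$$\frac12\le\frac14+\frac L{N\varepsilon^2}+\frac{2m\sqrt L}N.$$
One of the last two terms is at least $1/8$, which proves the bound. ∎

**Proof of Corollary 2.** (a) With $\lambda=1/(2\kappa)$, integrating the tail bound gives $\mathbb E_{Q^m}e^{\lambda mh^2(A,Q)}\le2e^{D(Q)/2}$. Apply Theorem 3(b) with $\theta=Q$ nearly minimizing $b(Q)+D(Q)$, and with $\xi+\log2$ in place of $\xi$. Then use
$$\sum_ih^2(P_i,\hat P)\le2b(Q)+2nh^2(Q,\hat P).$$

(b) Theorem 4 at accuracy $\varepsilon/3$ gives $1\Rightarrow2$. Theorem 3(a) at accuracy $\varepsilon/3$, with $t$ a small multiple of $n\varepsilon^2$, gives $2\Rightarrow3$. The implication $3\Rightarrow1$ is immediate. ∎

**The $\rho$-estimator can lose a factor $n$.** Let $v=n^3$. For $\theta\in\{-1,0,1\}^v$, an observation from $P_\theta$ equals $\theta$ with probability $0.01$. Otherwise it is a pair $(j,\sigma)\in[v]\times\{\pm1\}$, drawn with probability $(1+\sigma\theta_j)/(2v)$.

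The estimator that reads off $\theta$ when it appears satisfies $\mathbb E\,e^{0.01mh^2}\le2$. By Theorem 3(b), inequality (1) is attainable with universal $\kappa$ and $D=1$.

The unpenalized $\rho$-estimator on this model minimizes, up to an additive constant,
$$\Upsilon(\theta)=\max_{\theta'}\sum_i\psi\Big(\sqrt{p_{\theta'}(X_i)/p_\theta(X_i)}\Big),\qquad\psi(x)=\frac{x-1}{x+1}.$$
Under $P_0$, with probability tending to one, at most $0.02n$ observations reveal the parameter and the others have distinct indices $j$. Choose $\theta^\circ$ to match all the observed signs. Then $\Upsilon(\theta^\circ)\le0.02n$, while
$$\Upsilon(0)\ge0.98n\,\psi(\sqrt2)-0.02n\ge0.14n.$$
So the $\rho$-estimator does not select $0$, and its squared error is at least $0.01$.

## 7. Proof of Theorem 2

### Part (a)

Let $F$ be an $r$-cluster. Project the given estimator onto a finite $\delta$-net of $\operatorname{conv}F$, and call the result $A$. For $Q\in\operatorname{conv}F$ we have $h(A,Q)\le2h(\hat P,Q)+\delta$. So (3) gives, for every probability $P$,

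$$\mathbb E_{P^n}h^2(A,Q)\le32\kappa h^2(P,Q)+18\delta^2.\tag{12}$$

Let $Q_k$ be the average of $k$ independent uniform elements of $F$. Say that $Q_k$ has a *$(J,e)$-description* if there is a finitely valued random $Z\in\operatorname{conv}F$ with
$$I(Q_k;Z)\le J,\qquad\mathbb E\,h^2(Q_k,Z)\le e.$$
We construct one for large $k$, and then reduce $k$ to $1$.

*Large $k$.* Let $k\ge n^3$ and let $\bar P$ be the barycentre of $F$. To sample $n$ points from $Q_k$, choose one of its $k$ components for each point. Given that no component is chosen twice, the sample has law $\bar P^n$. Its marginal law is therefore within $n^2/(2k)\le\delta^2/2$ of $\bar P^n$ in total variation. Applying (12) at $Q_k$ and at $\bar P$ gives
$$\mathbb E\,h^2(Q_k,\bar P)\le2\cdot18\delta^2+2(18\delta^2+\delta^2/2)=73\delta^2.$$
Thus $Q_k$ has a $(0,73\delta^2)$-description.

*From $ak$ to $k$.* Let $Z$ be a $(J,e)$-description of $Q_{ak}$, with $e\ge\delta^2$. View $Q_{ak}$ as the average of $a$ independent copies of $Q_k$, and put $\beta=Q_k(q_k>4az)$. Lemma 3 gives $I(Q_k;Z)\le J/a$ and $\mathbb E\beta\le8e$. Lemma 1 gives $\beta\le8r^2$.

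Define a probability $P'$ by
$$p'=q_k\mathbf 1\{q_k\le4az\}+\beta z.$$
Then $h^2(P',Q_k)\le\beta$, so $h^2(P',Z)\le18r^2$. Since $p'\le5az$, Lemma 1 gives
$$\mathrm{KL}(P'\|Z)\le144r^2\log(5a).$$

Draw $X^n$ from $P'$ and set $Z'=A(X^n)$. We have $I(Q_k;Z')\le I(Q_k;Z)+I(Q_k;X^n\mid Z)$. Together with (12), this shows that $Z'$ is a description of $Q_k$ with parameters

$$\big(J/a+144nr^2\log(5a),\ \ 274\kappa e\big).\tag{13}$$

*Iteration.* Let $a_0=2$, $a_{j+1}=2^{a_j}$, $k_0=1$ and $k_j=a_1\cdots a_j$. With $s=1+\log^*n$ we have $k_s\ge n^3$. For $j\ge1$,
$$450+144\log(5a_j)\le450\,a_{j-1}.$$
By downward induction using (13), $Q_{k_j}$ has a description with parameters
$$\big(450\,a_jnr^2,\ \ 73(274\kappa)^{s-j}\delta^2\big).$$

At $j=0$, the variable $Q_1$ is uniform on $F$. Put $e_0=73(274\kappa)^s\delta^2$ and suppose $r^2\ge128e_0$. By Markov's inequality, the description is within $r/8$ of $Q_1$, and so identifies it, with probability at least $1/2$. Fano's inequality gives
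$$\log|F|\le2(900nr^2+\log2)\le2048nr^2.$$
Hence $\varepsilon_{2048n}^2\le128e_0$. Lemma 2 completes the proof. ∎

### The examples

Both examples hide information in a rarely observed component, an idea used in [10] for nonconvex models.

Let $v=9n$, and let $\mu$ range over all probabilities on $\{0,1\}^v$. Let $G_a(\mu)$ be the law of $(I,\theta_I)$, where $\theta\sim\mu$ and $I$ is independent and uniform on $[v]^a$. This law is affine in $\mu$.

By the Varshamov–Gilbert bound, there are at least $e^{v/8}$ vectors with pairwise Hamming distances greater than $v/4$. For two of them, $h^2(G_1(\delta_\theta),G_1(\delta_{\theta'}))>1/4$. Consequently, any model that contains $G_1(\mu)$ as a labelled component of fixed weight at least $1/2$ has $d(1)\ge v/8>n$, and so $\varepsilon_n\ge1$.

**Part (c).** Put $w=n^{-1/2}$. With probability $w$ observe $\theta\sim\mu$ itself, and otherwise observe a draw from $G_1(\mu)$.

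Let $N$ be the number of fully observed vectors, and let $\hat\mu$ be their empirical law, chosen arbitrarily if $N=0$. Applying $2h^2\le\chi^2$ to each coordinate gives
$$\mathbb E\big[h^2(G_1(\hat\mu),G_1(\mu))\mid N\big]\le\frac1{N+1}.$$
Hence $R_n\le w+\mathbb E\frac1{N+1}\le w+\frac1{nw}=2n^{-1/2}$. ∎

**Part (b).** Put
$$s=\lfloor\tfrac12\log^*n\rfloor,\qquad\eta=2^{-s},\qquad a_1=1,\qquad k_j=40\cdot2^{a_j}\eta^{-5},\qquad a_{j+1}=k_ja_j.$$
For $j\ge2$ we have $a_{j+1}\le a_j^22^{a_j}$, and so $4a_{j+1}\le2^{4a_j}$. Thus $\log^*a_s\le(\frac12+o(1))\log^*n$. In particular, $2^{a_s}\le\log n$ for large $n$.

An observation from $P_\mu$ carries label $j\in\{1,\dots,s\}$ with probability $2^{-j}$, and is then drawn from $G_{a_j}(\mu)$. With the remaining probability $\eta$ it is a dummy symbol. This model is convex and has $\varepsilon_n\ge1$.

With $m=\lfloor n/2\rfloor$ and $\lambda=1/16$, we construct an estimator $A$ such that

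$$\mathbb E_{P_\mu^m}\exp\big(\lambda mh^2(A,P_\mu)\big)\le e^{m\eta}\quad\text{for all }\mu.\tag{14}$$

Theorem 3(b), integrated over $\xi$, then gives (3) with $\kappa=C$ and $\delta^2=C\eta$, as required.

We estimate component $j<s$ from the $N_j$ observations labelled $j+1$. Call $j$ *starved* if $N_j<m2^{-j-2}$. Component $s$ and the starved components are estimated arbitrarily. If $h_j$ is the Hellinger error on component $j$, then $h^2(A,P_\mu)=\sum_j2^{-j}h_j^2$.

*A component that is not starved.* Write $a=a_j$. Approximating $\mu$ by an empirical law of $2^a\eta^{-2}$ draws changes $G_a(\mu)$ by at most $\eta$ in expected total variation. So the family $\{G_a(\mu)\}$ has a total variation $\eta$-net of log-cardinality at most $v2^a\eta^{-2}$.

Cut each observation labelled $j+1$ into $k_j$ blocks of length $a$. Condition on the labels and on the latent vectors $\theta$. The $N_jk_j$ blocks are then independent, with average law $G_a(\mu_j)$, where $\mu_j$ is the empirical law of the $N_j$ latent vectors.

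Use the minimum distance estimate of Yatracos [15]. It is the net point closest to the empirical law of the blocks, uniformly over the sets $\{g>g'\}$ with $g,g'$ in the net. It is within $5\eta$ of $G_a(\mu_j)$ in total variation, unless one of these empirical frequencies deviates from its mean by more than $\eta$. Since $N_j\ge m\eta/2$ and $v\le19m$, Hoeffding's inequality bounds that probability by
$$2\exp\big(2v2^a\eta^{-2}-2N_jk_j\eta^2\big)\le e^{-m}.$$
Outside this event,
$$h_j^2\le10\eta+2h^2\big(G_a(\mu_j),G_a(\mu)\big).$$

The last squared distance is an average over $I$ of squared distances between a law on $2^a$ points and its empirical version from $N_j$ draws. For such an empirical law $\hat\pi$ of $\pi$, the method of types gives
$$\mathbb E\,e^{N_j\mathrm{KL}(\hat\pi\|\pi)}\le(N_j+1)^{2^a}.$$
We also have $2\lambda m2^{-j}\le N_j$. Jensen's inequality over $I$ therefore yields
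$$\mathbb E\big[e^{\lambda m2^{-j}h_j^2}\mid\text{labels}\big]\le2e^{10\lambda m2^{-j}\eta}(m+1)^{2^{a}}.$$
Here the exceptional event contributes at most $e^{\lambda m-m}\le1$.

*Combining the components.* Given the labels, the errors $h_j$ are independent. For a set $J$ of components, $\sum_{j\in J}N_j$ is binomial with mean $m\sum_{j\in J}2^{-j-1}$. By Chernoff's bound, all members of $J$ are starved with probability at most $\exp(-\lambda m\sum_{j\in J}2^{-j})$. This cancels their largest possible contribution to the exponential in (14).

Component $s$ contributes a factor of at most $e^{\lambda m\eta}$. Summing over the at most $2^s$ possible starved sets, the left side of (14) is at most
$$e^{11\lambda m\eta}\,4^s(m+1)^{s2^{a_s}}.$$
For large $n$ this is at most $e^{m\eta}$. ∎
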